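\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Large deviations for Sinai billiards]{Large deviation principle for planar Sinai billiards with arbitrary horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The collision map of a planar Sinai billiard mixes exponentially, and time averages are known to obey large deviation estimates near their mean. We prove the full level 2 large deviation principle for its Liouville measure, on every table with disjoint $C^3$ scatterers of positive curvature. The horizon may be infinite, and no condition is imposed on tangential orbits. The rate function is the Lyapunov exponent minus the entropy, except on measures charging certain tangential periodic orbits, where it is infinite. The main step shows that any two nearby orbits with a common itinerary determine a large rectangle of orbits with that itinerary, however closely they pass by other scatterers.
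\end{abstract}
\maketitle

\section{Introduction}

Place finitely many pairwise disjoint closed convex scatterers on $\mathbb R^2/\mathbb Z^2$, each bounded by a $C^3$ curve of positive curvature, and let a point particle move among them with elastic reflections. We identify this table with its periodic lift to the plane. A collision is described by the arclength $r$ on the boundary and the angle $\varphi\in[-\pi/2,\pi/2]$ between the outgoing velocity and the normal. These pairs form a compact space $M$. The collision map $T$ preserves the probability measure $d\mu=\mathrm{const}\cdot\cos\varphi\,dr\,d\varphi$, which is ergodic \cite{Si}. Thus the empirical distribution
$\delta_x^n=(1/n)\sum_{j=0}^{n-1}\delta_{T^jx}$
converges to $\mu$ almost surely. We determine the exponential rate of the probability that it lies near any other measure.

Free flights are allowed to be unbounded. This covers, for example, the table with one circular scatterer of any admissible radius.

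We count only transversal collisions. For $x$ in $M^\circ=\{|\varphi|<\pi/2\}$, the point $Tx$ is the next collision lying in $M^\circ$. This convention changes $T$ only on a $\mu$-null set, and makes it a Borel bijection of $M^\circ$. Between collisions an orbit may be tangent to scatterers; if it never is, we call it \emph{regular}. Follow a periodic orbit for all time, exchanging the words left and right at each collision. We call the orbit \emph{pinched} if it is tangent to a scatterer on its left and also to one on its right.

Let $\mathcal M$ be the space of Borel probability measures on $M$ with the weak topology, and write $\nu(f)=\int f\,d\nu$. For a $T$-invariant $\nu$ on $M^\circ$, let $h(\nu)$ be its entropy and $\chi(\nu)=\nu(\psi)$ its positive Lyapunov exponent, where $\psi$ is the logarithm of the unstable expansion (Sect.~\ref{exp}). The exponent is finite exactly when $\log\cos\varphi$ is integrable, and then the entropy is finite too. Define
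\[
I(\nu)=\chi(\nu)-h(\nu)
\]
if $\nu$ is invariant, $\chi(\nu)<\infty$ and $\nu$ gives no mass to pinched orbits. For all other $\nu\in\mathcal M$ put $I(\nu)=\infty$.

\begin{theorem}
For every table as above, $I$ is lower semicontinuous, and
\[
\varliminf_{n\to\infty}\frac1n\log\mu\{x\colon\delta_x^n\in\mathcal G\}\geq-\inf_{\mathcal G}I,
\qquad
\varlimsup_{n\to\infty}\frac1n\log\mu\{x\colon\delta_x^n\in\mathcal K\}\leq-\inf_{\mathcal K}I
\]
for all open $\mathcal G\subset\mathcal M$ and all closed $\mathcal K\subset\mathcal M$.
\end{theorem}

Write $S_nf=\sum_{j=0}^{n-1}f\circ T^j$. Since $I$ is convex, the contraction principle, Varadhan's lemma and convex duality \cite[Chap.~4]{DZe} give two consequences.

\begin{cor}
Let $f\in C(M)$. If $a<\nu(f)<b$ for some $\nu$ with $I(\nu)<\infty$, then
\[
\lim_{n\to\infty}\frac1n\log\mu\left\{a\leq\frac1nS_nf\leq b\right\}
=-\min\{I(\nu)\colon a\leq\nu(f)\leq b\}.
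\]
\end{cor}

\begin{cor}
For every $f\in C(M)$ the limit $P(f)=\lim_n(1/n)\log\mu(e^{S_nf})$ exists, and
\[
P(f)=\max_{\nu\in\mathcal M}\{\nu(f)-I(\nu)\},\qquad
I(\nu)=\sup_{f\in C(M)}\{\nu(f)-P(f)\}.
\]
\end{cor}

For uniformly hyperbolic diffeomorphisms, results of this form go back to \cite{Ki,OP,Y90}. For billiards, exponential mixing was proved by Young \cite{Y98} with finite horizon and by Chernov \cite{Ch} with infinite horizon. Large deviation estimates followed in the work of Melbourne and Nicol \cite{MN}, Rey-Bellet and Young \cite{RY}, and Demers and Zhang \cite{DZ}. They identify the rate for H\"older or piecewise H\"older observables on a small interval around the mean. To our knowledge, no published result gives the rate on its whole range, for either horizon. A thermodynamic formalism has been developed under finite horizon by Baladi and Demers \cite{BD}, and Climenhaga and Day \cite{CD} proved there that the measure of maximal entropy is always unique. With infinite horizon the topological entropy is itself infinite \cite{ChT}.

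The lower bound is the harder half of the theorem. It requires us to join orbit segments typical for an arbitrary invariant measure $\nu$. Finiteness of $\chi(\nu)$ controls the collisions which these orbits make, but gives no evident control of how closely they pass by the scatterers which they miss. Such near misses cut the local invariant manifolds. The theory of Katok and Strelcyn \cite{KS} and the coding of Lima and Matheus \cite{LM} assume that the logarithm of the distance to the singularities is integrable, a condition which can fail even with positive entropy \cite{CDLZ}. We use no such assumption.

Our main task is to prove the following statement about unstable curves, which are defined in Sect.~\ref{exp}.

\begin{prop}
There is $\delta>0$, depending only on the table, with the following property. Let $\nu$ be ergodic with $I(\nu)<\infty$, let $f_1,\dots,f_d$ be Lipschitz functions on $M$, and let $\eps>0$. Then there is $N\geq1$ such that every unstable curve of length at least $\delta$ contains at least $e^{(h(\nu)-\eps)N}$ disjoint subcurves $W'$ for which:
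\begin{itemize}
\item[(a)] $T^N$ is smooth on $W'$, and $T^NW'$ has length at least $\delta$;
\item[(b)] the derivative of $T^N$ along $W'$ is at most $e^{(\chi(\nu)+\eps)N}$;
\item[(c)] $|(1/N)S_Nf_i-\nu(f_i)|\leq\eps$ on $W'$ for $i=1,\dots,d$.
\end{itemize}
\end{prop}

This implies the lower bound. Let $I(\nu)<\infty$, and fix $f_1,\dots,f_d$ and $\eps$. By ergodic decomposition there is a finite convex combination $\sum_lp_l\nu_l$ of ergodic measures whose integrals of the $f_i$ are within $\eps$ of $\nu(f_i)$, and with $\sum_lp_lI(\nu_l)\leq I(\nu)+\eps$. Let $N_l$ be given by the proposition for $\nu_l$. Start with a curve of length $\delta$, and apply the proposition $\lceil p_ln/N_l\rceil$ times for each $l$ in turn. We obtain disjoint subcurves of total length at least
\[
\exp\bigl(-n(I(\nu)+3\eps)-O(1)\bigr),
\]
on which $|\delta_x^n(f_i)-\nu(f_i)|\leq3\eps$ for large $n$. Integrating over a family of parallel unstable segments in $\{|\varphi|\leq\pi/4\}$ gives the same bound for $\mu$. Lipschitz functions generate the weak topology, so the lower bound follows.

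To prove the proposition we use two typical orbits instead of one. Suppose they stay close for a long time and separate at both ends. No scatterer enters the thin region between them. This region has at most one narrow waist, and only one scatterer can be near the waist, because scatterers are disjoint. Pushing the middle orbit away from that scatterer produces a whole rectangle of orbits, whose sides are only subexponentially small. We then regain a fixed scale at a subexponential cost in time and measure. This last device was used for interval maps by Chung and Takahasi \cite{CT}, and by Chung, Rivera-Letelier and Takahasi \cite{CRT}. Here it rests on the growth and equidistribution theorems in \cite{CM}.

Sect.~2 contains preliminary estimates, Sect.~3 the proof of the proposition, and Sect.~4 the upper bound. Our connecting orbits have few collisions, but with infinite horizon we do not control their duration. We therefore make no claim about the billiard flow.

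\section{Preliminary estimates}

We write $X\lesssim Y$ if $X\leq CY$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. The constant $C$ depends only on the table and may change from line to line, also when it is an exponent. The length of a curve $W$ is $|W|$.

\subsection{Expansion}\label{exp}

For $x\in M^\circ$ put $x_j=T^jx$. Let $c_j$ and $K_j$ be the values of $\cos\varphi$ and of the boundary curvature at $x_j$. \emph{Flight $j$} is the segment from $x_j$ to $x_{j+1}$, and $\tau_j$ is its length. Let $\tau_*$ be the least distance between two scatterers in the plane, and put
\[
\gamma_j=\min(c_j,c_{j+1}),\qquad R_j=2K_j/c_j,\qquad
\lambda=\log\bigl(1+\tau_*\min(1,2K_{\min})\bigr).
\]
The \emph{symbol} $\omega(x)$ is the ordered pair of scatterers joined by flight $0$, up to translation, and $|\omega|$ is their distance. Long flights occur only in finitely many corridors, whose description \cite[Sect.~4.10]{CM} gives
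\begin{equation}\label{corr}
\tau_j\lesssim\gamma_j^{-2},\qquad \#\{\omega\colon|\omega|\leq L\}\lesssim L.
\end{equation}

The cone $K_{\min}\leq d\varphi/dr\leq K_{\max}+1/\tau_*$ is invariant under $DT$. For a vector $v$ in it, use the equivalent norm $K|dr|+|d\varphi|$ and put $\beta_0=c_0/(K_0+d\varphi/dr)\in[0,1/(2K_{\min})]$. By the mirror equation, step $j$ multiplies this norm by
\begin{equation}\label{mirror}
e^{\psi_j}=1+R_{j+1}(\tau_j+\beta_j),\quad\text{where}\quad
\beta_{j+1}=\Bigl(R_{j+1}+\frac1{\tau_j+\beta_j}\Bigr)^{-1}.
\end{equation}
The map $\beta_j\mapsto\beta_{j+1}$ contracts by $e^{-2\lambda}$. Both $\beta_{j+1}$ and $\psi_j$ are uniformly Lipschitz in $\beta_j$, $\tau_j$ and $\log R_{j+1}$. Starting the recursion in the remote past therefore defines $\beta_0$ as a function of $x$, and we put $\psi(x)=\psi_0$. It also follows that
\begin{gather}
\psi\geq\lambda,\qquad e^{\psi}\asymp\tau_0/c_1\gtrsim|\omega|^{3/2},\qquad
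|DT^nv|\asymp e^{S_n\psi(x)}|v|,\label{jac}\\
|S_n\psi(x)-S_n\psi(x')|\lesssim1+\sum_{j<n}\Bigl(|\tau_j-\tau_j'|+\Bigl|\log\frac{R_{j+1}}{R'_{j+1}}\Bigr|\Bigr).\label{comp}
\end{gather}
The estimate for $DT^n$ applies when the first $n$ flights have no tangency. If this holds for all points of a curve, we say that $T^n$ is \emph{smooth} on the curve.

An \emph{unstable curve} is a $C^2$ curve in $M^\circ$ tangent to the cone, whose curvature is bounded by a fixed constant, as is that of all smooth pieces of its forward images. We choose the constant so that straight segments tangent to the cone qualify \cite[Prop.~4.29]{CM}. Unstable curves have uniformly bounded length. \emph{Stable curves} are their images under the time reversal $(r,\varphi)\mapsto(r,-\varphi)$.

\subsection{Itineraries}

The \emph{word} of an orbit segment is its sequence of symbols. For an unstable curve $W$ and a word $w$ of length $n$, let $W_w$ be the set of points of $W$ whose first $n$ flights follow $w$ without tangency. These sets cover $W$ up to a null set.

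\begin{lemma}\label{itin}
A point of $M^\circ$ is determined by its two-sided sequence of symbols. Moreover, there is $\delta_0>0$ such that $|T^nW_w|\lesssim1$ whenever $|W|\leq\delta_0$.
\end{lemma}

\begin{proof}
We use a finite-difference version of the usual monotone quadratic form. Take two orbits with the same symbols, with collision points $q_j,q_j'$ and outgoing velocities $v_j,v_j'$. Put $Q_j=\langle q_j-q_j',v_j-v_j'\rangle$. If $\mathbf n$ is the outer normal of the scatterer, the reflection law gives
\begin{align*}
Q_{j+1}-Q_j={}&\tfrac12(\tau_j+\tau_j')|v_j-v_j'|^2
+2c_{j+1}\langle q_{j+1}-q_{j+1}',\mathbf n(q_{j+1})\rangle\\
&+2c'_{j+1}\langle q_{j+1}'-q_{j+1},\mathbf n(q'_{j+1})\rangle.
\end{align*}
All three terms are nonnegative, and by strict convexity the last two vanish only if $q_{j+1}=q_{j+1}'$. If the symbols always agree, then $Q_j$ is bounded. Hence $v_j-v_j'$, and with it $Q_j$, tends to $0$ as $j\to\pm\infty$. Monotonicity gives $Q_j\equiv0$, so the orbits coincide.

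For distinct points of $W$, the angle between $q_0-q_0'$ and $v_0-v_0'$ is $|\varphi+\varphi'|/2+O(|r-r'|^2)$. Since $|\varphi+\varphi'|/2\leq\pi/2-K_{\min}|r-r'|/2$, we have $Q_0>0$ if $W$ is short. Thus $Q_n>0$ for distinct points of $W_w$, and the coordinate $r$ is injective on $T^nW_w$. Slopes in the cone are bounded, so the length estimate follows.
\end{proof}

Let $|W|\leq\delta_0$. Changing variables and using \eqref{corr} and \eqref{jac}, we obtain, for $n\geq1$ and measurable $E\subset W_w$,
\begin{gather}
|E|\lesssim\sup_Ee^{-S_n\psi},\label{cyl}\\
\int_We^{S_n\psi/4}\lesssim\sum_w\prod_{j<n}C|w_j|^{-9/8}\leq C^n.\label{moment}
\end{gather}
If $\chi(\nu)<\infty$, then $\log|\omega|$ is $\nu$-integrable. By \eqref{corr} the partition by symbols then has finite entropy, and by Lemma \ref{itin} it is a generator.

\subsection{Returning to a large scale}

We quote three results from \cite{CM}, all valid for finite and infinite horizon. The homogeneity strips are bounded by the lines $|\varphi|=\pi/2-k^{-2}$, $k\geq k_0$. Let $W$ be an unstable curve in one strip, with $|W|\leq\delta_0$ (decreased if necessary), and let $P_W$ be normalized length. Cutting at each step along singularities and strip boundaries divides $T^nW$ into \emph{H-components}. Let $\varrho_n(x)$ be the distance from $T^nx$ to the nearer endpoint of its H-component.
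\begin{itemize}
\item[(G1)] The derivative of $T^n$ along $W$ varies by at most a factor $C$ on the preimage of each H-component \cite[Lem.~5.27]{CM}.
\item[(G2)] If $n\geq C\log(1/|W|)$, then $P_W\{\varrho_n<s\}\lesssim s$ for all $s>0$ \cite[Thm.~5.53]{CM}.
\item[(G3)] There is $\theta\in(0,1)$ such that
$|P_W(f\circ T^n)-\mu(f)|\lesssim|W|^{-C}\theta^n\|f\|_{\rm Lip}$
for Lipschitz $f$. This is \cite[Thm.~7.31]{CM}, applied after the $O(\log(1/|W|))$ iterates which turn $W$ into a proper standard family.
\end{itemize}

\begin{lemma}\label{grow}
There is $\delta>0$ such that for every small $\rho$ there is an integer $k(\rho)\lesssim\log(1/\rho)$ with the following property. Every unstable curve of length at least $\rho$ contains finitely many disjoint subcurves $W_i\subset\{\cos\varphi\geq\rho^2\}$, on which $T^k$ is smooth with derivative at most $\rho^{-C}$, and
\[
|T^kW_i|\geq3\delta,\qquad\sum_i|T^kW_i|\geq1/\rho.
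\]
\end{lemma}

\begin{proof}
Pass to a subcurve $W$ of length $\rho^2$ which lies in one strip and on which $\cos\varphi\gtrsim\rho$. Let $k$ be a large multiple of $\log(1/\rho)$. By (G2), if $\delta$ is a small constant, H-components shorter than $3\delta$ carry at most a quarter of $P_W$. By \eqref{moment}, the derivative of $T^k$ exceeds a suitable power $\rho^{-C}$ on at most another quarter. Take the H-components which meet the image of the remaining half. By (G1) the derivative bound holds on their whole preimages, so there are finitely many. Their total length is $\gtrsim e^{\lambda k}\rho^2$, and hence at least $1/\rho$.
\end{proof}

This fixes $\delta$, which we take as small as needed. A curve \emph{crosses $V$ with margin $s$} if it meets $V$ at a point at distance at least $s$ from both of its own endpoints.

\begin{lemma}\label{connect}
For every small $\rho$ there is an integer $m(\rho)\lesssim\log(1/\rho)$ with the following property. Let $W$ be unstable with $|W|\geq\delta$, and $V$ stable with $|V|\geq\rho$. Then $W$ has a subcurve on which $T^m$ is smooth with derivative at most $\rho^{-C}$, and whose image crosses $V$ with margin $\rho^C$.
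\end{lemma}

\begin{proof}
We may assume that $|V|=\rho$, and replace $W$ by a subcurve of fixed length in one strip. Apply Lemma \ref{grow} to $V$ in reversed time. We get disjoint stable curves $V_i\subset T^{-k}V$ of length at least $3\delta$. The union $\Gamma$ of their middle thirds has length at least $1/(3\rho)$, and $\cos\varphi\gtrsim1$ on $\Gamma$.

Let $z\in\Gamma\cap V_i$. For $0\leq j\leq k$, the point $T^jz$ is at distance at least $\rho^C$ from the ends of $T^jV_i$. Hence $c_j(z)\geq\rho^C$. Also, each of the first $k$ flights of $z$ stays $\rho^C$ away from all scatterers other than the two it joins, because the flights of $V_i$ sweep out an unobstructed band on both sides of it. So, by \eqref{corr}, $T$ is smooth on a ball of radius $\rho^C$ about $T^jz$ for $j<k$, with $\|DT\|\lesssim e^{\psi(T^jz)}$ there. The bound on the backward derivative and \eqref{jac} give $S_k\psi(z)\lesssim\log(1/\rho)$. Thus, for a constant $C_1$,
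\begin{equation}\label{ball}
T^k\text{ is smooth on }B(z,\rho^{C_1}),\text{ and there }\|DT^k\|\leq\rho^{-C_1}.
\end{equation}

Put $\eta=\rho^{C_1+1}$. The set $\Gamma\cap B(z,\eta)$ lies in a single $V_i$. Otherwise an unstable segment of length $O(\eta)$ near $z$ would meet two of the $V_i$. Its image under $T^k$ would be an increasing curve of length $O(\rho)$ meeting the short decreasing curve $V$ twice. Therefore $\Gamma$ contains $\gtrsim1/(\eta\rho)$ points which are $\eta$-separated, and the function $f=\max(0,1-\dist(\cdot,\Gamma)/\eta)$ has $\mu(f)\gtrsim\eta/\rho$.

Let $l$ be a large multiple of $\log(1/\rho)$. By (G3), (G2) and \eqref{moment}, for any constant $C_2$,
\[
P_W\{\dist(T^lx,\Gamma)<\eta\}\gtrsim\eta/\rho,\qquad
P_W\{\varrho_l<C_2\eta\}\lesssim C_2\eta,\qquad
P_W\{e^{S_l\psi}>\rho^{-C}\}\leq\eta.
\]
For small $\rho$, some $x$ lies in the first set and in neither of the others. Stable and unstable curves are uniformly transversal. So if $C_2$ is large, the H-component of $T^lx$ crosses some $V_i$ with margin $\eta$, at distance $O(\eta)$ from $\Gamma$. Apply $T^k$ to the arc of length $2\eta$ centered at the crossing. By (G1) and \eqref{ball}, the lemma holds with $m=l+k$.
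\end{proof}

\subsection{Linearization along an orbit}

Fix an orbit segment $x_0,\dots,x_n$ with $n\geq2$, and put $t_j=\tau_0+\dots+\tau_{j-1}$. Along flight $j$ use Cartesian coordinates $(t,u)$ in which the flight is $[t_j,t_{j+1}]\times\{0\}$. The $u$-axis points to the left for even $j$ and to the right for odd $j$. A nearby line is the graph of an affine function $\xi_j$. Let $|\xi_j|$ be its maximum modulus on $[t_j,t_{j+1}]$.

Reflect this line in the scatterer of $x_{j+1}$, disregarding all other scatterers. For $|\xi_j|\leq C^{-1}c_{j+1}^2$ we obtain a line $F_j(\xi_j)$ near flight $j+1$. The linear part $A_j$ of $F_j$ preserves the value at $t_{j+1}$ and adds $R_{j+1}$ times this value to the slope. By implicit differentiation, the point of impact has first and second derivatives $O(c_{j+1}^{-1})$ and $O(c_{j+1}^{-3})$ with respect to the line. Since $\tau_{j+1}\lesssim c_{j+1}^{-2}$,
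\begin{equation}\label{taylor}
|F_j(\xi_j)|\lesssim c_{j+1}^{-3}|\xi_j|,\qquad
|F_j(\xi_j)-A_j\xi_j|\lesssim c_{j+1}^{-5}|\xi_j|^2.
\end{equation}

Let $\eta_0>0$ be a small constant. A \emph{companion} of the segment is a sequence $\xi=(\xi_0,\dots,\xi_{n-1})$ such that
\[
\xi_{j+1}=F_j(\xi_j),\qquad \|\xi\|:=\sum_j\gamma_j^{-8}|\xi_j|\leq\eta_0.
\]
It describes a broken line reflected by the same scatterers. Its collision states $x_j'$ satisfy
\begin{equation}\label{states}
\dist(x_j',x_j)+\dist(x_{j+1}',x_{j+1})\lesssim\gamma_j^{-1}|\xi_j|.
\end{equation}
A companion is \emph{free} if it enters the interior of no scatterer, that is, if it is an orbit segment of $T$.

Let $U$ and $S$ be the continuous piecewise affine solutions on $[0,t_n]$ of the linear recursion given by the $A_j$, normalized by
\[
U'(0)=U(0),\quad U(t_n)=1,\qquad S'(t_n)=-S(t_n),\quad S(0)=1.
\]
Both are positive, $U$ increases and $S$ decreases. At the start of flight $j$ we have $\min(1,2K_{\min})\leq U'/U\lesssim1/c_j$, and symmetrically for $S$ at its end. Hence
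\begin{equation}\label{US}
e^\lambda\leq\frac{U(t_{j+1})}{U(t_j)}\lesssim\frac{\tau_j}{c_j},\qquad
e^\lambda\leq\frac{S(t_j)}{S(t_{j+1})}\lesssim\frac{\tau_j}{c_{j+1}},\qquad
\frac{U'}{U}\gtrsim\frac1{\tau_j}\ \text{ on flight }j.
\end{equation}
Let $S_j=S(t_j)$ and $U_j=U(t_{j+1})$ be the maxima on flight $j$. Write $\xi_j=a_jS+b_jU$ there. The lower bounds $e^\lambda$ in \eqref{US} give
\[
e_j:=|a_j|S_j+|b_j|U_j\asymp|\xi_j|.
\]
We call $(a,b)=(a_0,b_{n-1})$ the \emph{data} of $\xi$.

\begin{lemma}\label{lin}
Let $A,B\geq0$, and put $E=AS+BU$ and $E_j=AS_j+BU_j$. If $\eta_0$ is small, the following hold.
\begin{itemize}
\item[(a)] A companion with data $|a|\leq A$, $|b|\leq B$ satisfies $|\xi_j|\lesssim E_j$ and
\[
|\xi_j(t)-aS(t)-bU(t)|\lesssim\gamma_j^{-3}\|\xi\|E(t)\qquad(t_j\leq t\leq t_{j+1}).
\]
If $A=|a|$ and $B=|b|$, then $|\xi_j|\asymp E_j$.
\item[(b)] If $\sum_j\gamma_j^{-8}E_j$ is below a small constant, every $(a,b)$ with $|a|\leq A$, $|b|\leq B$ is the data of a companion.
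\end{itemize}
\end{lemma}

\begin{proof}
We use Perron's method. Assume $(A,B)\neq(0,0)$; the remaining case follows by taking a limit. Write $F_j(\xi_j)-A_j\xi_j=g_jS+h_jU$ on flight $j+1$. By \eqref{corr}, \eqref{taylor} and \eqref{US},
\[
|g_j|S_j+|h_j|U_j\lesssim\gamma_j^{-8}e_j^2.
\]
The conditions $\xi_{j+1}=F_j(\xi_j)$ with data $(a,b)$ are equivalent to
\begin{equation}\label{perron}
a_j=a+\sum_{i<j}g_i,\qquad b_j=b-\sum_{j\leq i\leq n-2}h_i.
\end{equation}
By monotonicity, $S_jE_i\leq S_iE_j$ for $i<j$, and $U_jE_i\leq U_iE_j$ for $i\geq j$. With $D=\max_ie_i/E_i$ it follows that
\begin{equation}\label{green}
S_j\sum_{i<j}|g_i|+U_j\sum_{i\geq j}|h_i|\lesssim DE_j\sum_i\gamma_i^{-8}e_i.
\end{equation}
For a companion this gives $D\leq1+C\eta_0D$, so $D\leq2$, and then
\[
|a_j-a|S_j+|b_j-b|U_j\lesssim\|\xi\|E_j.
\]
Since $E(t)\gtrsim\gamma_j^3E_j$ on flight $j$, part (a) follows.

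For (b), \eqref{green} shows that the right sides of \eqref{perron} define a continuous self-map of the compact convex set $\{e_j\leq2E_j\text{ for all }j\}$. A fixed point is the required companion.
\end{proof}

\section{Proof of the proposition}

In Sect.~\ref{near} and \ref{rect} we turn one free companion into a rectangle of orbits, and show that unstable curves pass through it. In Sect.~\ref{per} and \ref{pairs} we find enough segments with suitable companions. For a segment $x_0,\dots,x_n$ we write $\gamma=\min_{j<n}\gamma_j$.

\subsection{Scatterers near a flight}\label{near}

Call a point \emph{marked} for flight $j$ if it lies within $\tau_*/10$ of that flight and belongs to a scatterer other than the two which the flight joins. Its abscissa lies in $[t_j+\tau_*/2,\,t_{j+1}-\tau_*/2]$. For small $\eta_0$, each flight of a companion stays within $\tau_*/10$ of the corresponding flight. So a companion which avoids all marked points is free and has no tangency.

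\begin{lemma}\label{side}
A scatterer containing a marked point for flight $j$ lies either in $\{u\geq0\}$ or in $\{u\leq0\}$. Call it \emph{upper} or \emph{lower} accordingly. If $\xi$ is a free companion, an upper scatterer lies in $\{u\geq\xi_j(t)\}$ and a lower one in $\{u\leq\xi_j(t)\}$.
\end{lemma}

\begin{proof}
The interior of the scatterer misses the flight. Suppose it met the line $u=0$ elsewhere. By convexity the scatterer would contain the segment from that point to the marked point. This segment passes within $\tau_*/10$ of an endpoint of the flight, contrary to the definition of $\tau_*$.

The same argument applies to the flight of a free companion. Finally, the scatterer contains a disc of fixed radius, and the two lines are $O(\eta_0)$-close near it. Its center, and hence the scatterer, is on the same side of both lines.
\end{proof}

For $(a,b)\neq(0,0)$ put $Y=aS+bU$ and $E=|a|S+|b|U$. If $ab\geq0$, then $Y/E$ is constant and equal to $\pm1$. Otherwise
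\[
Y/E=\pm\tanh(\vartheta/2),\qquad\vartheta=\log\frac{|b|U}{|a|S},
\]
and $\vartheta'\gtrsim\gamma^2$ by \eqref{corr} and \eqref{US}. Let $\kappa$ be a small constant multiple of $\gamma^2$. In all cases $Y/E$ is monotone, and
\begin{equation}\label{waist}
J=\{t\colon|Y(t)|<\kappa E(t)\}\ \text{ is empty or an interval shorter than }\tau_*/4.
\end{equation}

\subsection{Construction of a rectangle from two orbits}\label{rect}

\begin{lemma}\label{box}
There is a constant $\eta_1>0$ with the following property. Let $\xi$ be a free companion with data $(a,b)$, where $ab\neq0$ and $\|\xi\|\leq\eta_1\gamma^5$. Then there is a rectangle
\[
\mathcal R=\{(a',b')\colon|a'-a_*|\leq\kappa|a|/8,\ |b'-b_*|\leq\kappa|b|/8\}
\]
all of whose points are data of companions. Every companion $\xi'$ with data in $\mathcal R$ is free, has no tangency, and satisfies $\|\xi'\|\lesssim\|\xi\|$.
\end{lemma}

\begin{proof}
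Consider the marked points with abscissa in $J$. By \eqref{waist} they belong to a single flight and are less than $\tau_*$ apart. So they all lie in one scatterer. Put $\sigma=-1$ if this scatterer is upper, and $\sigma=1$ if it is lower or there is none. Define
\[
a_*=\frac a2+\frac{\sigma\kappa|a|}4,\qquad b_*=\frac b2+\frac{\sigma\kappa|b|}4,\qquad
Y_*=a_*S+b_*U=\frac Y2+\frac{\sigma\kappa E}4.
\]
Then $\mathcal R\subset[-|a|,|a|]\times[-|b|,|b|]$. Apply Lemma \ref{lin} with $A=|a|$ and $B=|b|$. Since $E_j\asymp|\xi_j|$, it gives the existence of the companions and the bound $\|\xi'\|\lesssim\|\xi\|$. If $\eta_1$ is small, it also gives
\[
|\xi-Y|\leq\frac{\kappa E}{100},\qquad|\xi'-Y_*|\leq\frac{\kappa E}8+\frac{\kappa E}{100}.
\]

Let $(t,u)$ be a marked point of an upper scatterer. By Lemma \ref{side},
\[
u\geq\max(0,\xi(t))\geq\frac{Y(t)}2+\frac{|Y(t)|}2-\frac{\kappa E(t)}{100}.
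\]
If $t\notin J$ then $|Y(t)|\geq\kappa E(t)$, and if $t\in J$ then $\sigma=-1$. In both cases
\[
u-Y_*(t)\geq\Bigl(\frac14-\frac1{100}\Bigr)\kappa E(t),
\]
so $u>\xi'(t)$. Symmetrically, $u<\xi'(t)$ at marked points of lower scatterers. Thus $\xi'$ avoids every marked point.
\end{proof}

Call the segment $x_0,\dots,x_n$ \emph{$\rho$-paired} if $\gamma\geq\rho$ and it has a free companion with
\[
\|\xi\|\leq\eta_1\gamma^5,\qquad|\xi_0|\geq\rho,\qquad|\xi_{n-1}|\geq\rho.
\]

\begin{lemma}\label{pass}
Let $\rho$ be small with $\rho\geq e^{-\lambda n/20}$, and let $x_0,\dots,x_n$ be $\rho$-paired. There is a stable curve $V$ with $|V|\geq\rho^6$ such that every unstable curve crossing $V$ with margin $e^{-\lambda n/2}$ has a subcurve $W'$ for which:
\begin{itemize}
\item[(a)] $T^n$ is smooth on $W'$, its points follow the word of the segment, and $|T^nW'|\geq\rho^6$;
\item[(b)] every $x'\in W'$ satisfies $\sum_{j\leq n}\dist(x_j',x_j)\lesssim1$ and $|S_n\psi(x')-S_n\psi(x)|\lesssim1$.
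\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lin}(a) and \eqref{US}, $\rho\leq|\xi_0|\lesssim|a|+e^{-\lambda n}$. Hence $|a|\gtrsim\rho$, and likewise $|b|\gtrsim\rho$. The rectangle $\mathcal R$ of Lemma \ref{box} thus has sides $\gtrsim\rho^3$.

For $s\in\{1/2,1\}$ let $\mathcal R_s$ be $\mathcal R$ scaled by $s$ about its center. Let $\Omega_s\subset M$ be the set of initial states of companions with data in $\mathcal R_s$. These companions have $\|\xi'\|\lesssim\eta_1$, and we may assume that this bound is less than $\eta_0/2$. Therefore $\Omega_s$ is compact, $T^n$ is smooth near it, and the data of its boundary points lie on $\partial\mathcal R_s$. By \eqref{corr}, $a'$ is a Lipschitz function of $x_0'$ and $b'$ is a Lipschitz function of $x_n'$, with constants $O(\rho^{-2})$.

Let $W$ be an unstable curve through a point of $\Omega_{1/2}$, extending at least $e^{-\lambda n/2}$ on both sides of it. Let $W'$ be the component of $W\cap\Omega_1$ containing this point. Since $|T^nW'|\lesssim1$, we have $|W'|\lesssim e^{-\lambda n}$. So the endpoints of $W'$ have data on $\partial\mathcal R_1$. Along $W'$ the coordinate $a'$ varies by only $O(\rho^{-2}e^{-\lambda n})=O(\rho^{18})$. Hence $b'$ varies by $\gtrsim\rho^3$, and $|T^nW'|\gtrsim\rho^5$. This gives (a).

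By \eqref{states}, each of $\dist(x_j',x_j)$, $|\tau_j'-\tau_j|$ and $|\log(R'_{j+1}/R_{j+1})|$ is $O(\gamma_j^{-2}|\xi_j'|)$. Summing and using \eqref{comp} gives (b).

It remains to find $V\subset\Omega_{1/2}$. Let $z$ be an initial state with data $(a_*,b_*)$. Take a straight stable segment centered at $T^nz$ of length $2e^{-\lambda n/2}$. It lies in $M^\circ$, because $c_n(z)\gtrsim\rho$. Let $V$ be the preimage under $T^n$ of the component containing $T^nz$ of its intersection with $T^n\Omega_{1/2}$. The preceding argument in reversed time gives $|V|\gtrsim\rho^5$.
\end{proof}

\subsection{Periodic orbits}\label{per}

The second part of the next lemma is needed for the upper bound.

\begin{lemma}\label{periodic}
Let $x$ be periodic.
\begin{itemize}
\item[(a)] If its orbit is not pinched, there is $\rho>0$ such that $x_0,\dots,x_n$ is $\rho$-paired for all $n\geq2$.
\item[(b)] If it is pinched, there is $n$ such that no regular orbit follows the word of $x_0,\dots,x_n$ arbitrarily closely: the companions given by regular orbits have $\|\xi\|$ bounded away from zero.
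\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that all scatterers tangent to the orbit are upper. By periodicity the $\gamma_j$ are bounded below. Take $A=B=s$ in Lemma \ref{lin}, with $s>0$ small and independent of $n$. By \eqref{US}, $\sum_jE_j\lesssim s$. So there is a companion with data $(-s,-s)$, with $\|\xi\|\leq\eta_1\gamma^5$, with $|\xi_0|,|\xi_{n-1}|\gtrsim s$, and with $\xi(t)<0$ for all $t$. It misses the tangent scatterers. The other scatterers which a flight does not join are at a positive distance from it, so the companion misses them too if $s$ is small.

(b) Choose $n$ so that the segment has tangencies at times $t'<t''<t'''$, with scatterers which are upper, lower and upper, respectively. These times are at least $\tau_*$ apart. A regular orbit gives a nonzero free companion $\xi$, whose data are nonzero by Lemma \ref{lin}(a). By Lemma \ref{side}, $\xi(t')\leq0$, $\xi(t'')\geq0$ and $\xi(t''')\leq0$. If $\|\xi\|$ is small enough, Lemma \ref{lin}(a) then gives
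\[
(Y/E)(t')<\kappa,\qquad(Y/E)(t'')>-\kappa,\qquad(Y/E)(t''')<\kappa.
\]
Since $Y/E$ is monotone, $J$ contains $[t',t'']$ or $[t'',t''']$. This contradicts \eqref{waist}.
\end{proof}

\subsection{Selection of pairs of typical orbits}\label{pairs}

Let $\nu$ and $f_1,\dots,f_d$ be as in the proposition, and write $h=h(\nu)$.

\begin{lemma}\label{select}
For every small $\eps>0$ there are arbitrarily large $n$ for which one can find at least $e^{(h-3\eps)n}$ orbit segments of length $n$ with distinct words, each of which is $e^{-50\eps n}$-paired and satisfies
\[
|S_nf(x_0)-n\nu(f)|\leq3\eps n\qquad\text{for }f\in\{f_1,\dots,f_d,\psi\}.
\]
\end{lemma}

\begin{proof}
If $\nu$ is periodic, use Lemma \ref{periodic}(a). Assume from now on that $\nu$ has no atoms.

\smallskip
\emph{Step 1: a set of typical points.} Let $[x]_i^j$ be the set of points which have the same symbols as $x$ at times $i,\dots,j-1$. There are a set $G$ with $\nu(G)>0$ and a number $L$ such that for $x\in G$ and all integers $i<j$, with $m=\max(|i|,|j|)$,
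\begin{gather}
c_j(x)\geq e^{-\eps|j|-L},\qquad
\Bigl|\sum_{l=i}^{j-1}f(x_l)-(j-i)\nu(f)\Bigr|\leq\eps m+L,\label{typ1}\\
\nu([x]_i^j)\leq e^{-h(j-i)+\eps m+L}.\label{typ2}
\end{gather}
Here $f$ ranges over the functions in the statement. The estimates \eqref{typ1} follow from the ergodic theorem. For \eqref{typ2}, take a set of positive measure on which the Shannon--McMillan--Breiman convergence is uniform. Almost every orbit visits it at some time $l\geq i$ with $l-i=o(|i|)$ as $|i|\to\infty$. Now use $[x]_i^j\subset[x]_l^j$ if $l<j$, and the trivial bound otherwise.

Put $g_j=e^{-\eps(|j|+1)-L}$ and $\theta_j=\eta e^{-20\eps|j|}$, where $\eta>0$ is small depending on $\eps$ and $L$. For $x,y\in G$ let $d_j=\dist(x_j,y_j)$. We claim that if $d_j\leq\theta_j$, then
\begin{equation}\label{follow}
x\text{ and }y\text{ have the same symbols at times }j-1\text{ and }j,\quad
d_{j\pm1}\lesssim g_j^{-3}d_j.
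\end{equation}
Indeed, both flights $j$ have length $O(g_j^{-2})$. Along them the two rays are $O(g_j^{-2}d_j)$ apart, which is much less than $g_j^2$. The shorter flight hits its scatterer with $\cos\varphi\geq g_j$. The other ray therefore enters that scatterer within $O(g_j^{-3}d_j)$ of the same point, and its flight must end there. The backward assertion follows by time reversal.

\smallskip
\emph{Step 2: a partner for almost every point.} Fix a large integer $N_0$. For almost every $x\in G$, the point $(x_j)_{|j|\leq N_0}$ lies in the support of the corresponding image of $\nu|_G$. So the set of $y\in G$ with $d_j\leq\theta_j$ for $|j|\leq N_0$ has positive measure.

The points with the same forward symbols as $x$ form a null set. Otherwise recurrence would make these symbols periodic, and by invariance and Lemma \ref{itin} the measure $\nu$ would have an atom. The same holds for backward symbols. By \eqref{follow} we can thus choose $y\in G$ such that the maximal integer interval $[s,t]\ni0$ on which $d_j\leq\theta_j$ is finite and contains $[-N_0,N_0]$. Put $n_0=t-s$.

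The orbit of $y$ gives lines with $|\xi_j|\lesssim g_j^{-2}d_j$ for $s\leq j<t$. Since $\sum_jg_j^{-10}\theta_j$ is small, they form a free companion of $x_s,\dots,x_t$. By maximality, \eqref{follow} and \eqref{states},
\[
\theta_{t+1}<d_{t+1}\lesssim g_t^{-4}|\xi_{t-1}|.
\]
The other end is similar. Hence, if $N_0$ is large,
\begin{equation}\label{ends}
|\xi_s|\geq e^{-25\eps n_0},\qquad|\xi_{t-1}|\geq e^{-25\eps n_0}.
\end{equation}

\smallskip
\emph{Step 3: shortening the segment.} Lemma \ref{lin}(a) and \eqref{US} give
$|\xi_j|\lesssim e^{-\lambda\min(j-s,\,t-j)}$.
Let $i,\dots,i+n-1$ be the maximal run of flights, containing the middle one, on which $|\xi_j|\leq e^{-15\eps n_0}$. Then $n\geq(1-C\eps)n_0\geq n_0/2$.

On this shorter segment $\gamma\geq e^{-\eps n_0-L}$, and the restricted companion satisfies
\[
\|\xi\|\leq n_0\gamma^{-8}e^{-15\eps n_0}\leq\eta_1\gamma^5.
\]
Each end flight of the run is either an original end, where \eqref{ends} applies, or is adjacent to a flight with $|\xi_j|>e^{-15\eps n_0}$. In the latter case \eqref{taylor}, or its time reversal, gives the same lower bound $e^{-25\eps n_0}$. Thus $x_i,\dots,x_{i+n}$ is $e^{-50\eps n}$-paired. Since $|i|$ and $|i+n|$ are at most $2n$, the required bounds on sums follow from \eqref{typ1}.

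\smallskip
\emph{Step 4: counting.} The sets $[x]_i^{i+n}$ obtained in this way cover almost all of $G$, and they have $n\geq N_0$ and $|i|\leq2n$. Suppose that each pair $(i,n)$ gave fewer than $e^{(h-3\eps)n}$ words. Then \eqref{typ2} would yield
\[
\nu(G)\leq\sum_{n\geq N_0}(4n+1)e^{-\eps n+L},
\]
which is false for large $N_0$.
\end{proof}

\subsection{End of the proof}

Take $\eps$ small, take $n$ and the segments from Lemma \ref{select}, and put $\rho=e^{-50\eps n}$. With the integers of Lemmas \ref{grow} and \ref{connect}, set
\[
m=m(\rho^6),\qquad k=k(\rho^6),\qquad N=m+n+k=(1+O(\eps))n.
\]
Let $W$ be an unstable curve with $|W|\geq\delta$. For one of the selected segments, let $V$ be the stable curve of Lemma \ref{pass}.

By Lemma \ref{connect}, a subcurve of $W$ crosses $V$ after $m$ steps, with margin $\rho^C\geq e^{-\lambda n/2}$. By Lemma \ref{pass}, a smaller subcurve then follows the segment for $n$ steps and ends with length at least $\rho^6$. By Lemma \ref{grow}, a still smaller one has length at least $\delta$ after $k$ further steps.

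On this last subcurve the derivative of $T^N$ is at most $\rho^{-C}e^{(\chi(\nu)+3\eps)n}$. Lemma \ref{pass}(b) gives $S_Nf_i=N\nu(f_i)+O(\eps N)$ there. Different segments give disjoint subcurves, since their symbols at times $m,\dots,m+n-1$ differ. So the proposition holds with a multiple of $\eps$ in place of $\eps$. The multiple depends only on the table, $h(\nu)$ and the $f_i$, and the proposition follows. \qed

\section{The upper bound}

We first pass to a compact extension. Compactify the set of symbols by one point $\infty$. Let $Z$ be the closure, in the product topology, of the set of sequences $(x_j,\omega(x_j))_{j\in\mathbb Z}$ given by regular orbits. It is compact and shift invariant. Let $\pi\colon Z\to M$ be the projection to $x_0$. For regular $x$, let $\tilde\delta_x^n$ be the empirical distribution of its lift to $Z$.

The functions $\tau_j$ and $R_j$ extend continuously to $Z$ with values in $(0,\infty]$. By the uniform contraction in \eqref{mirror}, so does $\psi$. Let $Z^\circ$ be the set where $\psi$ is finite along the whole orbit. A point of $Z^\circ$ has finite flights which avoid the interiors of the scatterers, and its collisions are transversal. So it is an orbit of $T$, together with its symbols. By Lemma \ref{periodic}(b), it is not pinched. Hence every invariant probability measure $\tilde\nu$ on $Z$ with $\tilde\nu(\psi)<\infty$ satisfies
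\begin{equation}\label{lift}
I(\pi_*\tilde\nu)=\tilde\nu(\psi)-h(\tilde\nu).
\end{equation}

\begin{lemma}\label{upper}
Let $\tilde\nu$ be a probability measure on $Z$, and let $t<I(\pi_*\tilde\nu)$. Then $\tilde\nu$ has a neighborhood $\mathcal U$ such that
\[
\varlimsup_{n\to\infty}\frac1n\log\mu\{\tilde\delta_x^n\in\mathcal U\}\leq-t.
\]
\end{lemma}

\begin{proof}
If $\tilde\nu$ is not invariant, a small neighborhood contains no $\tilde\delta_x^n$ with $n$ large. Assume that it is invariant, and let $\mathcal U$ be a closed convex neighborhood.

Let $\mathcal P_L$ be the partition of $Z$ by the symbol at time $0$, with $\infty$ and all symbols satisfying $|\omega|>L$ merged into one element. It is finite, and its elements are open and closed. Put $\psi_L=\psi/4$ on the merged element and $\psi_L=\psi$ elsewhere. On the merged element, \eqref{jac} gives $e^{-\psi}\leq C|\omega|^{-9/8}e^{-\psi_L}$. By \eqref{corr}, $\sum_{|\omega|>L}C|\omega|^{-9/8}\leq1$ for large $L$.

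Foliate $M$ by short unstable segments and apply \eqref{cyl} to each word. Summing first over the merged symbols, we get
\[
\mu\{\tilde\delta_x^n\in\mathcal U\}\lesssim
\sum_{P}\sup\{e^{-S_n\psi_L(x)}\colon x\text{ regular, lifting into }P,\ \tilde\delta_x^n\in\mathcal U\},
\]
where $P$ runs over the length $n$ cylinders of $\mathcal P_L$.

We now follow Misiurewicz's proof of the variational principle \cite[Thm.~9.10]{Wa}. For each nonzero term choose a point attaining at least half the supremum. Weight the lifted points by $e^{-S_n\psi_L}$, normalize, and average over $n$ shifts. The resulting measures lie in $\mathcal U$ by convexity, and their accumulation points are invariant. Since $\mathcal P_L$ is finite with open and closed elements, and $\psi_L$ is positive and lower semicontinuous, that proof gives
\[
\varlimsup_{n\to\infty}\frac1n\log\mu\{\tilde\delta_x^n\in\mathcal U\}
\leq\sup\{h(\zeta,\mathcal P_L)-\zeta(\psi_L)\colon\zeta\in\mathcal U\text{ invariant}\}.
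\]

The expression in braces is upper semicontinuous in $\zeta$. As $\mathcal U$ shrinks, the supremum therefore tends to $h(\tilde\nu,\mathcal P_L)-\tilde\nu(\psi_L)$. This equals $-\infty$ if $\tilde\nu(\psi)=\infty$. Otherwise it is at most $h(\tilde\nu)-\tilde\nu(\psi_L)$, which tends to $-I(\pi_*\tilde\nu)$ as $L\to\infty$ by \eqref{lift}.
\end{proof}

To finish the proof of the theorem, let $\nu\in\mathcal M$ and $t<I(\nu)$. The measures on $Z$ projecting to $\nu$ form a compact set, possibly empty. Cover it by finitely many open neighborhoods from Lemma \ref{upper}. By compactness their union contains the preimage of an open neighborhood $\mathcal G$ of $\nu$. Hence
\[
\varlimsup_{n\to\infty}\frac1n\log\mu\{\delta_x^n\in\mathcal G\}\leq-t.
\]
Covering a closed subset of the compact space $\mathcal M$ by finitely many such neighborhoods gives the upper bound. Comparing the last inequality with the lower bound gives $I\geq t$ on $\mathcal G$, so $I$ is lower semicontinuous. \qed

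\end{document}
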